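\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb{R}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[The fractional De Giorgi conjecture]{One-dimensional symmetry of stable and monotone solutions of the Allen--Cahn equation\\ in a weakly nonlocal regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded entire solutions of the fractional Allen--Cahn equation $(-\Delta)^su=u-u^3$ when $s$ is close to $1$. We show that stable solutions are one-dimensional up to dimension six, with no assumption on the growth of their energy.

As a result, for these values of $s$, the fractional version of De Giorgi's conjecture holds up to dimension seven, with no assumption on the limits at infinity.

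Both statements gain one dimension if one assumes the stable Bernstein theorem for classical minimal hypersurfaces in $\R^7$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Allen--Cahn equation describes two phases which coexist and are separated by a thin interface. When the particles interact at long range, the Laplacian is replaced by its fractional power $(-\Delta)^s$, with $s\in(0,1)$. Equations of this type also arise in boundary reactions and in crystal dislocations.

A guiding question in the subject is the conjecture of De Giorgi~\cite{DG}: up to dimension eight, a bounded entire solution which is monotone in one direction should depend on one variable only. For the Laplacian, this was proved in dimensions two and three in~\cite{GG,AC}, and up to dimension eight in~\cite{Sa09} for solutions tending to $\pm1$ in the direction of monotonicity. It fails in dimension nine~\cite{DKW}.

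To dispense with the assumption on the limits, one has to classify the stable solutions in one dimension less. This was achieved only recently, in $\R^3$ in~\cite{CFFFS,LLW} and in $\R^7$ in~\cite{OAI}.

For the fractional Laplacian, stable solutions are one-dimensional in the plane~\cite{CSM,SiV,CS} and monotone solutions are one-dimensional in $\R^3$, see~\cite{CC,DFV}. When $s=\frac12$, one more dimension was gained in~\cite{FS}. When $s<\frac12$, the problem was reduced in~\cite{CCS} to the flatness of stable nonlocal minimal cones, which is now known up to dimension seven if $s$ is close to $\frac12$, see~\cite{CDSV,DSTV}.

These last results rest on the sharp, or almost sharp, energy bounds that stability provides when $s\le\frac12$. Such bounds are not available when $s>\frac12$. In this range, Savin~\cite{Sa18} proved the conjecture for solutions with limits $\pm1$, but we know of no result for general monotone solutions in dimension five or higher.

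Our goal is to treat these dimensions when $s$ is close to $1$. We take the strategy from the work of Dipierro, Medina and Valdinoci~\cite{DMV} on ground states with nonlocal Neumann conditions, which builds in turn on~\cite{FV}. One argues by contradiction along a sequence $s\nearrow1$ and identifies the limit by a classical rigidity theorem. The remaining error is then divided by its own size and ruled out by the nondegeneracy of the classical solution.\medskip

Let us now state the results precisely. By a solution we always mean a function $u\in C^2(\R^n)$, with $|u|\le1$, such that
\begin{equation}\label{AC}
(-\Delta)^su=u-u^3\qquad\text{in }\R^n,
\end{equation}
where $(-\Delta)^s$ has symbol $|\xi|^{2s}$. In dimension one there is a unique increasing solution $g_s$ with $g_s(0)=0$ and $g_s(\pm\infty)=\pm1$, and it is odd~\cite{CS}. For $s=1$, it is $g_1(t)=\tanh(t/\sqrt2)$.

\begin{definition}
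A \emph{planar layer} is a function of the form $g_s(e\cdot x+c)$, with $|e|=1$ and $c\in\R$. A solution $u$ is \emph{stable} if
$$\int_{\R^n}(1-3u^2)\xi^2\,dx\le\int_{\R^n}|(-\Delta)^{s/2}\xi|^2\,dx\qquad\text{for all }\xi\in C^\infty_c(\R^n).$$
\end{definition}

\begin{theorem}[Stable solutions]\label{th:stable}
There exists $s_\star\in(\frac12,1)$ such that, if $s\in(s_\star,1)$ and $n\le6$, every stable solution of~\eqref{AC} is either a planar layer or one of the constants $\pm1$.
\end{theorem}

\begin{theorem}[Monotone solutions]\label{th:monotone}
Let $s\in(s_\star,1)$ and $n\le7$. Then, every solution of~\eqref{AC} with $\partial_{x_n}u>0$ is a planar layer.
\end{theorem}

The proofs use the following two statements of the local theory.
\begin{itemize}
\item[$(A_n)$] For $s=1$, every stable solution of~\eqref{AC} in $\R^n$ is either a planar layer or one of the constants $\pm1$.
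\item[$(B_n)$] Every complete, connected, two-sided, stable minimal hypersurface immersed in $\R^n$, with bounded second fundamental form, is flat.
\end{itemize}
Statement $(A_n)$ holds for $n\le7$ by the preprint~\cite{OAI}. Statement $(B_n)$ holds for $n\le6$, even without the curvature bound: see~\cite{dCP,FCS} for $n=3$, \cite{CL} for $n=4$, \cite{CLMS} for $n=5$ and~\cite{Ma} for $n=6$.

The rest of our argument works also for $n=7$. We do not prove $(B_7)$, and we keep it as an explicit hypothesis in the last dimension of the conjecture.

\begin{theorem}[The last dimension]\label{th:last}
Assume $(B_7)$. Then, for a possibly larger $s_\star$, Theorem~\ref{th:stable} holds for $n=7$ and Theorem~\ref{th:monotone} holds for $n=8$.
\end{theorem}

The number $s_\star$ comes from a compactness argument and is not explicit.

We now compare our method with the earlier ones. The first difference with~\cite{DMV,FV} is that ground states are localized, while an interface is unbounded. Compactness only says that, near each of its zeros, $u$ is close to some planar layer. The nodal set may still bend slowly and have many sheets, at scales over which we have no control in terms of $s$. For this reason, we apply the normalization argument around every point of the nodal set, and use it to estimate the mean curvature.

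A second point is the interaction between the sheets. For $s=1$, Wang and Wei~\cite{WW} showed that it is governed by a Toda system, whose stability forces the sheets apart by an argument of Farina~\cite{Fa}. See also~\cite{CM}, and~\cite{CDSV} for nonlocal minimal surfaces. We follow this general plan. In our case, however, two sheets at distance $\ell$ attract each other with a force of order $e^{-\sqrt2\ell}+(1-s)\ell^{-2s}$. Either term can prevail, so the problem is not a perturbation of the one in~\cite{WW}.

A third difference is technical. We invert $(-\Delta)^s+2$ and work with the function $3u-u^3$, which reaches its limits much faster than the resolvent kernel decays. Stability then becomes an integral inequality in which the interaction appears at leading order, and no second order expansion of $u$ is needed.

Section~\ref{S:kernel} contains the estimates which are uniform as $s\nearrow1$, and Section~\ref{S:nodal} describes the nodal set. Its mean curvature and the separation of its sheets are estimated in Sections~\ref{S:H} and~\ref{S:sep}. The main results are proved in Sections~\ref{S:stable} and~\ref{S:monotone}.

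\section{The resolvent kernel and the classical limit}\label{S:kernel}

Stability is preserved when one adds or removes a variable on which the solution does not depend. Hence, until the end of Section~\ref{S:stable}, we take $3\le n\le7$. We also take $s\in[0.99,1)$ and set $\theta:=1-s$. Constants are independent of $s$ and of the solution, and we write $x=(x',x_n)$.

We define
$$\omega(t):=e^{-\sqrt2t}+\theta(1+t)^{-2s}\quad\text{for }t\ge0,\qquad \omega(t):=\omega(0)\quad\text{for }t<0.$$
This function is nonincreasing, bounded by $2$ and log-convex on $[0,+\infty)$. Therefore
\begin{equation}\label{mult}
\omega(t-\tau)\,\omega(|\tau|)\le2\omega(t)\qquad\text{for all }t,\tau\in\R.
\end{equation}

Let $G$ and $Y$ be the kernels of $((-\Delta)^s+2)^{-1}$ and $(-\Delta+2)^{-1}$. We recall that
\begin{equation}\label{Y}
\int_{\R^{n-1}}Y(y',t)\,dy'=\frac{e^{-\sqrt2|t|}}{2\sqrt2},
\end{equation}
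and that $Y\le Ce^{-\sqrt2|x|}$ and $|\nabla^kY|\le C_kY$ for $|x|\ge1$.

\begin{lemma}\label{lem:G}
The kernel $G$ is positive and radially decreasing, has integral $\frac12$, and satisfies
\begin{equation}\label{G1}
\|\nabla G\|_{L^1}+\int_{\R^{n-1}}G(y',0)\,dy'\le C,\qquad G+|x||\nabla G|\le\frac{C}{|x|^n(1+|x|)^{2s}}.
\end{equation}
As $s\nearrow1$, it tends to $Y$ in $L^1(\R^n)$ and locally uniformly in $\R^n\setminus\{0\}$.

Moreover, $G=Y+\theta\Gamma$, where $|\nabla^k\Gamma|\le C_k|x|^{-n-2s-k}$ for $|x|\ge1$, and
\begin{equation}\label{G2}
|x|^{n+2s}\,\Gamma(x)\to c_n>0\qquad\text{as }|x|\to+\infty\text{ and }s\nearrow1.
\end{equation}
\end{lemma}

\begin{proof}
Let $Y_\lambda(x)=\lambda^{(n-2)/2}Y_1(\sqrt\lambda x)$ be the kernel of $(-\Delta+\lambda)^{-1}$. By Kato's formula~\cite{Ka},
$$G=\int_0^{+\infty}\rho(\lambda)Y_\lambda\,d\lambda,\qquad
\rho(\lambda):=\frac{\sin\pi\theta}{\pi}\,\frac{\lambda^s}{(\lambda^s-2\cos\pi\theta)^2+4\sin^2\pi\theta}.$$
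Outside $[1,3]$, we have $\rho\le C\theta\min\{\lambda^s,\lambda^{-s}\}$. In the variable $\lambda^s$, the function $2\lambda^{-s}\rho$ is a Poisson kernel of width $2\sin\pi\theta$. A Taylor expansion thus gives, for every $h\in C^2([1,3])$,
\begin{equation}\label{Poisson}
\Big|\int_1^3\rho\,h\,d\lambda-h(2)\Big|\le C\theta\|h\|_{C^2([1,3])}.
\end{equation}
Now, $Y_\lambda$ is positive and radially decreasing, with $\|Y_\lambda\|_{L^1}=\lambda^{-1}$. Both $\|\nabla Y_\lambda\|_{L^1}$ and $\int Y_\lambda(y',0)\,dy'$ are multiples of $\lambda^{-1/2}$, and $Y_\lambda+|x||\nabla Y_\lambda|\le C\lambda^{-1}|x|^{-n}$. This proves the convergence to $Y$, the first bound in~\eqref{G1}, and the second one for $|x|\le1$.

Let $|x|\ge1$. By~\eqref{Poisson}, the integral over $\lambda>1$ equals $Y+O(\theta e^{-|x|/2})$, and the same holds for its derivatives. For $\lambda<1$, we have $\rho=\frac{\sin\pi\theta}{4\pi}\lambda^s(1+O(\lambda^s))$. Taking $\lambda|x|^2$ as the new variable in this range, we obtain the remaining claims.
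\end{proof}

We will use the notation
$$\gamma:=c_n\int_{\{y_n>1\}}\frac{dy}{|y|^{n+2}},\qquad \sigma:=\int_\R(g_1')^2\,dt,\qquad N(t):=3t-t^3,$$
and $g:=g_s$, $m:=N\circ g$, $m_1:=N\circ g_1$. On $[-1,1]$, the function $N$ increases from $-2$ to $2$, and $2-N(t)\le3(1-t)^2$. Since $e^{\sqrt2t}=(1+g_1)/(1-g_1)$, we have
\begin{equation}\label{moments}
\int_\R m_1'\,dt=4,\qquad\int_\R e^{\pm\sqrt2t}m_1'\,dt=8.
\end{equation}
Also, $m_1'=-g_1'''+2g_1'$, and the Fourier transform gives, for $e\in\R^{n-1}$,
\begin{equation}\label{tension}
\frac12\iiint Y(y',a-b)\,(e\cdot y')^2\,m_1'(a)\,m_1'(b)\,dy'\,da\,db=\sigma|e|^2.
\end{equation}

\begin{lemma}\label{lem:int}
Let $u$ be a solution and $v:=N(u)$. Then $u=G*v$ and $\|u\|_{C^k(\R^n)}\le C_k$ for every $k$. If $u$ is stable, then, for all $\xi\in L^2(\R^n)$,
\begin{equation}\label{BS}
\int N'(u)\xi\;G*(N'(u)\xi)\,dx\le\int N'(u)\xi^2\,dx.
\end{equation}
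In particular, for every bounded $\eta$ with compact support,
\begin{equation}\label{BS2}
\iint G(x-y)\,\partial_nv(x)\,\partial_nv(y)\,\eta(x)\big(\eta(x)-\eta(y)\big)\,dx\,dy\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Equation~\eqref{AC} reads $(-\Delta)^su+2u=v$, whence $u=G*v$. The bounds follow by induction, since $\nabla^{k+1}u=\nabla G*\nabla^kv$.

Inequality~\eqref{BS} is the Birman--Schwinger principle. Namely, let $w:=G*(N'(u)\xi)$ and let $I$ be the left-hand side of~\eqref{BS}. Stability gives $\int N'(u)w^2\le I$, and so $I^2\le I\int N'(u)\xi^2$ by the Cauchy--Schwarz inequality. The choice $\xi:=\eta\,\partial_nu$ gives~\eqref{BS2}.
\end{proof}

We often combine these bounds with the interpolation inequality
\begin{equation}\label{interp}
\sup_I|h^{(j)}|\le C_k\Big(|I|^{-j}\sup_I|h|+|I|^{k-j}\sup_I|h^{(k)}|\Big),\qquad j<k,
\end{equation}
on an interval $I$. In particular, if a function has bounded derivatives of all orders and is $O(\varepsilon)$ in a unit ball, its derivatives at the center are $O(\varepsilon^\alpha)$ for every $\alpha<1$.

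\begin{lemma}\label{lem:compact}
Let $s_j\nearrow1$ and let $u_j$ be stable solutions with $s=s_j$. Then a subsequence converges in $C^\infty_{\rm loc}(\R^n)$ to $\pm1$ or to a function $g_1(e\cdot x+c)$, with $|e|=1$.
\end{lemma}

\begin{proof}
By Lemmata~\ref{lem:G} and~\ref{lem:int}, a subsequence converges to a solution of $u=Y*N(u)$. Stability passes to the limit for each test function, and we apply $(A_n)$.
\end{proof}

\begin{lemma}\label{lem:layer}
As $s\nearrow1$, we have $g\to g_1$ in $C^\infty_{\rm loc}(\R)$. For $s$ close to $1$,
$$1-|g(t)|\le C\omega(|t|),\qquad |m'(t)|+|m''(t)|\le C\omega(|t|)^{1.9}.$$
\end{lemma}

\begin{proof}
Monotone solutions are stable, so the convergence follows from Lemma~\ref{lem:compact}.

Let $k(t):=\int G(y',t)\,dy'$. By Lemma~\ref{lem:G}, $k(t)\le C|\omega'(|t|)|\le C\omega(|t|)$. Hence, by~\eqref{mult},
$$k*\omega^{0.9}\le C\omega^{0.9}\int_0^{+\infty}|\omega'|\,\omega^{-0.9}\,d\tau\le C_0\,\omega^{0.9},$$
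with $C_0\ge1$. The function $h:=1-g$ satisfies $h=k*(2-m)\le3k*h^2$. Since $3h\le1/(2C_0)$ on a halfline independent of $s$, we get $h\le C\omega+(2C_0)^{-1}k*h$. By iteration, $h\le C\omega^{0.9}$. Thus, for $t>0$, using~\eqref{mult} again,
$$h(t)\le C\,k*\omega^{1.8}(t)\le C\omega(t)+C\int_0^t\omega(t-\tau)\,\omega(\tau)^{1.8}\,d\tau\le C\omega(t).$$
It follows that $2-|m(t)|\le C\omega(|t|)^2$, and we conclude by~\eqref{interp}.
\end{proof}

The nondegeneracy of $g_1$ will be used in the following form.

\begin{lemma}\label{lem:nondeg}
Let $\psi$ be smooth, with $|\psi|\le C(1+|x'|)^3$, and assume that
$$-\Delta\psi+2\psi-N'(g_1(x_n))\psi=\beta(x_n)\qquad\text{in }\R^n,$$
with $\beta$ bounded. Then $\psi=c(x')g_1'(x_n)+\psi_1(x_n)$, where $-\sigma\Delta c=\int\beta g_1'\,dt$. If $\beta=0$, one can take $\psi_1=0$.
\end{lemma}

\begin{proof}
Let $c:=\sigma^{-1}\int\psi g_1'\,dx_n$ and $\psi_1:=\psi-cg_1'$. Testing with $g_1'$ gives the equation for $c$.

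Suppose that $\beta=0$. Then $\psi=Y*(N'(g_1)\psi)$, so $\psi$ and its derivatives decay exponentially in $x_n$. The operator $-\partial_t^2+2-N'(g_1)$ is bounded below by $\frac32$ on the orthogonal complement of $g_1'$. Hence $E:=\int\psi_1^2\,dx_n$ satisfies $\Delta E\ge3E$. Since $E$ grows at most polynomially, a comparison with $\varepsilon\sum_{i<n}\cosh x_i$ gives $E=0$.

In general, we apply this to the difference between $\psi$ and its horizontal translates, and we find that $\psi_1$ does not depend on $x'$.
\end{proof}

\section{Geometry of the nodal set}\label{S:nodal}

From here to the end of Section~\ref{S:stable}, we suppose that there are $s_j\nearrow1$ and stable solutions $u_j$ which are neither $\pm1$ nor planar layers. We omit the index $j$ and pass to subsequences freely. The symbol $o(\cdot)$ refers to $j\to+\infty$. Estimates proved along arbitrary sequences of base points are uniform with respect to the base point.

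Let $\Sigma:=\{u=0\}$, and let $d$ be the distance from $\Sigma$, taken with the sign of $u$. We apply Lemma~\ref{lem:compact} to arbitrary translates of $u$. We find that $|u|\to1$ where $|d|\to+\infty$, and that $\Sigma$ is a smooth hypersurface, which converges to a hyperplane around each of its points.

We denote by $\nu:=\nabla u/|\nabla u|$ its normal, by $A$ its second fundamental form and by $H:=-\operatorname{div}_\Sigma\nu$ its mean curvature. Then
$$\kappa:=\sup_\Sigma|A|\to0\qquad\text{and}\qquad\|H\|_{C^1(\Sigma)}\to0.$$

\begin{lemma}
For large $j$, the set $\Sigma$ is not empty and $\kappa>0$.
\end{lemma}

\begin{proof}
If, say, $u>0$ everywhere, then $\sup(1-u)\to0$. Since $1-u=G*(2-v)\le\frac32\sup(1-u)^2$, we get $u\equiv1$, which is excluded.

If $\kappa=0$, then $\Sigma$ is a union of parallel hyperplanes. Let $e$ be parallel to them and suppose that $w:=\partial_eu\not\equiv0$. Since $w=G*(N'(u)w)$, there is a point at which $N'(u)|w|\ge\|w\|_{L^\infty}$. This point lies at bounded distance from $\Sigma$. After a rigid motion, $w/\|w\|_{L^\infty}$ converges to a bounded nonzero solution of the equation in Lemma~\ref{lem:nondeg}, with $\beta=0$, which vanishes on $\{x_n=0\}$. This is impossible. Hence $u$ depends on one variable $t$.

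We now use~\eqref{BS2} in dimension one, with the kernel $k$ of the proof of Lemma~\ref{lem:layer}. We take $\eta:=\zeta\operatorname{sgn}v'$, where $\zeta$ is a standard cutoff at scale $L$. After symmetrization,
$$\iint_{\{v'(t)v'(\tau)<0\}}k(t-\tau)\,|v'(t)v'(\tau)|\,(\zeta(t)+\zeta(\tau))^2\le C\iint k(t-\tau)(\zeta(t)-\zeta(\tau))^2\le C_sL^{1-2s}.$$
Letting $L\to+\infty$, we see that $u$ is monotone. Thus it is a planar layer, which is also excluded.
\end{proof}

We measure the separation of the sheets by
$$D_\Sigma:=\inf\big\{|p-q|:\ p,q\in\Sigma,\ \operatorname{dist}_\Sigma(p,q)\ge1/\kappa\big\},$$
the intrinsic distance between different components being infinite. Let $D_\star$ be the positive solution of
\begin{equation}\label{Dstar}
\omega(D_\star)=\max\{\kappa^{1.4},\,D_\star\kappa^{1.7}\}.
\end{equation}
Both numbers tend to $+\infty$. We set
$$D:=\min\{D_\Sigma,D_\star\},\quad F:=\omega(D),\quad T:=\frac D2,\quad R:=\kappa^{-0.9},\quad\varrho:=\min\{2D,\log^2\kappa\}.$$
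Thus $F$ is the expected size of the interaction. From the definitions,
\begin{equation}\label{scales}
D\le\kappa^{-0.6},\quad F\ge\kappa^{1.4},\quad\frac FD\ge\kappa^{1.7},\quad\omega(T)^2\le2F,\quad R^{-2s}+e^{-\varrho}=o\Big(\frac FD\Big).
\end{equation}
In particular, the mass of $G$ outside $B_{R/2}$ and that of $Y$ outside $B_\varrho$ are $o(F/D)$.

Given $p\in\Sigma$, the \emph{chart at $p$} is a system of coordinates in which $p=0$ and $\nu(p)=e_n$. Around each of its points, $\Sigma$ contains a graph over a tangent disk of radius $c/\kappa$, with Hessian bounded by $2\kappa$. If two such graphs are disjoint and their centers are at distance at most $10R$, their tangent planes form an angle $O(\sqrt{\kappa R})$. Indeed, they would otherwise meet within distance $\sqrt{R/\kappa}$.

Therefore $\Sigma\cap B_{10R}$ is covered by ordered disjoint \emph{sheets}
$$\Sigma_i=\{x_n=f_i(x'),\ |x'|<20R\}\subset\Sigma,\qquad|\nabla f_i|\le C\kappa^{0.05},\qquad|D^2f_i|\le2\kappa,$$
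with $0\in\Sigma_0$. Different sheets are at distance at least $D$, because a geodesic of length $\lambda\le1/\kappa$ has endpoints at distance at least $\lambda/2$. Consequently, $\{|d|<T\}$ is a regular tubular neighborhood of $\Sigma$.

Let $d_i$ be the signed distance from $\Sigma_i$. We take $d_0$ positive above $\Sigma_0$ and, for $i\ne0$, $d_i$ positive at the origin. In $B_{9R}$ we have $\nabla d_i=\pm e_n+O(\kappa^{0.05})$, and so
\begin{equation}\label{flat}
d_i(y)=d_i(x)\pm(y_n-x_n)+o(1)\qquad\text{if }|x-y|\le2\varrho.
\end{equation}

Our approximation of $v=N(u)$ is
$$V:=M(d),\qquad\text{where }M(t):=\begin{cases}m(t)&\text{if }|t|<T,\\2\operatorname{sgn}t&\text{if }|t|\ge T.\end{cases}$$
Notice that $|M-m|\le CF$. In a chart, the contribution of the other sheets is
$$Z:=\big(V-M(d_0)\big)\chi_{B_R}.$$
This function vanishes in $B_T$. In $B_R$, it is the sum of the terms $2-M(d_i)$, for $i\ne0$, with alternating signs on each side of $\Sigma_0$, and
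\begin{equation}\label{Z}
-\big(2-M(d_1)\big)\le Z\le2-M(d_{-1}).
\end{equation}
Terms corresponding to missing sheets are understood to be zero.

Finally, we set $\mathcal G:=G+Y+\theta(1+|x|)^{-n-2s}$, so that $|\nabla^kG|\le C_k\mathcal G$ for $|x|\ge1$.

\begin{lemma}\label{lem:shield}
In a chart, let $x\in B_{2R}$, $\tau\in\R$ and $\hat d:=\pm d_i$. Then
\begin{align}
\int_{B_{9R}\cap\{\hat d\le\tau\}}\mathcal G(x-y)\,dy&\le C\omega(\hat d(x)-\tau)+CF,\label{shield1}\\
\int_{B_{9R}}\mathcal G(x-y)\big(2-M(\hat d(y))\big)\,dy&\le C\omega(\hat d(x))+CF.\label{shield2}
\end{align}
\end{lemma}

\begin{proof}
For~\eqref{shield1}, we can assume that $\ell:=\hat d(x)-\tau\ge2$. The domain of integration is at distance at least $\ell$ from $x$, which takes care of the algebraic part of $\mathcal G$. By~\eqref{flat}, its intersection with $B_\varrho(x)$ lies in a halfspace at distance $\ell-1$ from $x$. Together with~\eqref{Y} and~\eqref{scales}, this takes care of $Y$.

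We now integrate~\eqref{shield1} against the measure $dM(\tau)$. The mass of $\{|\tau|\ge t\}$ is at most $C\omega(t)^2$, so $\int\omega(|\tau|)^{-1}dM\le C$. Thus~\eqref{shield2} follows from~\eqref{mult}.
\end{proof}

\section{Nondegeneracy and estimate of the mean curvature}\label{S:H}

Here we carry out the normalization argument.

\begin{proposition}\label{prop:H}
We have that
\begin{equation}\label{main}
\|v-V\|_{L^\infty(\R^n)}+\|H\|_{C^1(\Sigma)}\le CF
\end{equation}
and, with $\bar d:=\min\{|d|,T\}$,
\begin{equation}\label{tails}
2-|v|\le C\omega(\bar d)^2,\qquad|\nabla v|\le C\omega(\bar d)^{1.9}.
\end{equation}

Moreover, if in the chart at $p$ the sheet $\Sigma_1$ is at distance $\ell=O(D)$ from $p$, then
\begin{equation}\label{force}
\sigma H(p)\ge-16e^{-\sqrt2\ell}-16\gamma\,\theta D^{-2s}\,(D/\ell)^2-o(F).
\end{equation}
\end{proposition}

\begin{proof}
Let
$$\delta:=\|v-V\|_{L^\infty(\R^n)}+\|H\|_{C^1(\Sigma)}+F.$$
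By Lemma~\ref{lem:compact}, $\delta\to0$.\medskip

\noindent{\bf Step 1. A local model.}
We work in the chart at a point $p$. Let $q$ be the trace-free part of the quadratic Taylor polynomial of $f_0$ at the origin, and let
$$U(x):=g(x_n-q(x')).$$
The Schauder estimates for the mean curvature equation, at scale $1/\kappa$, give
$$[D^2f_0]_{C^{1/2}}\le C\big(\kappa^{3/2}+\|H\|_{C^1(\Sigma)}\big)\le C\delta.$$
Since $\Delta f_0(0)=H(p)$, it follows that $|f_0-q|\le C\delta(1+|y'|)^{5/2}$. Also, in $B_R$,
\begin{equation}\label{vertical}
y_n-f_0(y')=\big(1+O(\kappa^2|y'|^2)\big)\,d_0(y).
\end{equation}
Hence, by Lemma~\ref{lem:layer}, the function $P:=(m(d_0)-N(U))\chi_{B_R}$ satisfies
\begin{equation}\label{P}
\sup_{y_n}|P(y',y_n)|+\int_\R|P(y',y_n)|\,dy_n\le C\delta(1+|y'|)^{5/2}.
\end{equation}

We claim that, for fixed $L$,
\begin{equation}\label{model}
|G*N(U)-U|\le C_L\,\kappa^{1.45}\qquad\text{in }\{|x'|\le L\}.
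\end{equation}
Indeed, let $t:=x_n-q(x')$ and $h(z'):=q(x'+z')-q(x')$, so that
$$G*N(U)(x)=\int G(z)\,m(t+z_n-h(z'))\,dz.$$
We expand $m$ at $t+z_n$. The term of order zero gives $U(x)$. The linear term is absolutely integrable and gives zero, since $h$ is harmonic, $h(0)=0$ and $G$ is radial. The remainder has norm at most $C\min\{|h|,h^2\}\le C|h|^{1.45}$ in $L^1(dz_n)$. So it contributes at most
$$C_L\,\kappa^{1.45}\int_{\R^{n-1}}G(z',0)(1+|z'|)^{2.9}\,dz'.$$
This proves~\eqref{model}, by~\eqref{G1} and the inequality $1+2s\ge2.98$.

The derivatives of $G*N(U)$ are locally bounded, as one sees by differentiating $G$ in the far part of the integral. Hence~\eqref{model}, \eqref{interp} and~\eqref{scales} give
\begin{equation}\label{model2}
G*N(U)-U=o(F)\qquad\text{in }C^\infty_{\rm loc}(\R^n).
\end{equation}

Finally, we have the decomposition
\begin{equation}\label{decomp}
v-N(U)=E+P+Z\qquad\text{in }B_R,
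\end{equation}
where $E:=v-V+(M-m)(d_0)$ satisfies $|E|\le C\delta$.\medskip

\noindent{\bf Step 2. Estimates away from the nodal set.}
Let $x=te_n$, with $|t|<T$. We convolve~\eqref{decomp} with $G$ and use~\eqref{Z}, \eqref{shield2}, \eqref{P} and~\eqref{model}. This gives
\begin{equation}\label{away1}
|u(x)-g(t)|\le C\delta+C\omega(D-|t|).
\end{equation}
Since $N'(\tau)\le6(1-|\tau|)$, we deduce from Lemma~\ref{lem:layer} and~\eqref{mult} that
$$|v-V|(x)\le C\big(\omega(|t|)+\delta\big)\big(\delta+\omega(D-|t|)\big)\le C\big(\omega(|t|)+\delta\big)\delta+CF.$$

Suppose instead that $|d(x)|\ge T$, say with $u(x)>0$. Then $G*(2-V)(x)\le C\omega(T)$. This is clear if $d(x)\ge R$. Otherwise, it follows from~\eqref{shield2}, applied to the two sheets adjacent to $x$ in the chart at a nearest point. Thus
\begin{equation}\label{away2}
1-|u(x)|\le C\omega(T)+C\delta,
\end{equation}
and $|v-V|(x)\le CF+C\delta^2$. In both cases,
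\begin{equation}\label{away3}
|v-V|\le C\big(\omega(\bar d)+\delta\big)\delta+CF.
\end{equation}

\noindent{\bf Step 3. The field generated by the other sheets.}
Let $\ell_\pm\ge D$ be the distances from $p$ to $\Sigma_{\pm1}$. We claim that, locally uniformly in $x$,
\begin{equation}\label{field}
G*Z(x)=2e^{-\sqrt2(\ell_-+x_n)}-2e^{-\sqrt2(\ell_+-x_n)}+\theta\int\Gamma Z\,dy+o(F).
\end{equation}
Since $Z$ vanishes in $B_T$, the gradient of $\theta\Gamma*Z$ is locally $O(\theta D^{-1-2s})=o(F)$. It remains to compute $Y*Z$.

The sum of the terms of $Z$ with $|i|\ge2$ is bounded and vanishes in $B_{3D/2}$, so it contributes $o(F)$. By~\eqref{flat} and~\eqref{Y}, the term with $i=1$ contributes
$$-\Big(\frac14+o(1)\Big)e^{-\sqrt2(\ell_+-x_n)}\int e^{\sqrt2\tau}\,dM(\tau)+o(F).$$
By Lemma~\ref{lem:layer} and an integration by parts, the part of this integral with $\tau>L$ is at most $Ce^{-\sqrt2L}+C\theta e^{\sqrt2T}$. Therefore, by~\eqref{moments}, the integral equals $8+o(1)+O(\theta e^{\sqrt2T})$. The last error is harmless, because $\theta e^{-\sqrt2(D-T)}=o(F)$. The term with $i=-1$ is symmetric, and~\eqref{field} follows.

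Up to a subsequence, we thus have
$$\frac{G*Z}{\delta}\to\Xi(x_n):=2a_-e^{-\sqrt2x_n}-2a_+e^{\sqrt2x_n}+b,$$
where $a_\pm:=\lim e^{-\sqrt2\ell_\pm}/\delta$ and $b:=\lim\theta\delta^{-1}\int\Gamma Z$. These three numbers vanish if $F=o(\delta)$.\medskip

\noindent{\bf Step 4. The linearized equation.}
Let
$$\psi:=\frac{u-U}\delta\qquad\text{and}\qquad\Psi:=\frac{v-N(U)}\delta.$$
By~\eqref{model2}, $\psi=G*\Psi+o(1)$ in $C^\infty_{\rm loc}$. By~\eqref{decomp}, \eqref{P} and~\eqref{shield2}, the function $\mathcal G*|\Psi|$ is locally bounded. Moreover, $\Psi$ is the product of $\psi$ and a polynomial in $u$ and $U$.

We split $\Psi$ by a cutoff. The convolution of $G$ with the far part has bounded derivatives of all orders, while the convolution with the near part gains one derivative. By induction, $\psi$ is bounded in $C^k_{\rm loc}$ for all $k$. Hence $\psi\to\psi_\infty$ in $C^\infty_{\rm loc}$.

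Since $Z$ vanishes in $B_T$, we have that $(E+P)/\delta\to N'(g_1)\psi_\infty$ locally uniformly, and this limit is bounded by $C(1+|y'|)^{5/2}$. As $\frac52<1+2s$, the bounds on $E$ and $P$ allow us to pass to the limit in the convolution. We obtain
$$\psi_\infty=Y*\big(N'(g_1)\psi_\infty\big)+\Xi.$$
Thus Lemma~\ref{lem:nondeg} applies to $\psi_\infty-\Xi$, with $\beta:=N'(g_1)\Xi$. It shows that $\psi_\infty$ is the sum of $c(x')g_1'(x_n)$ and a function of $x_n$, where, by~\eqref{moments},
$$-\sigma\Delta c=\int m_1'\,\Xi\,dt=16(a_--a_+)+4b.$$

On $\Sigma_0$ we have $g(f_0-q)+\delta\psi(x',f_0)=0$. Therefore
\begin{equation}\label{graph}
\frac{f_0-q}\delta\to-\frac{\psi_\infty(x',0)}{g_1'(0)}\qquad\text{in }C^\infty_{\rm loc}(\R^{n-1}).
\end{equation}
Since $H(p)=\Delta f_0(0)$ and $\nabla H(p)=\nabla\Delta f_0(0)$, we conclude that
\begin{equation}\label{Hlimit}
\frac{\sigma H(p)}\delta\to16(a_--a_+)+4b\qquad\text{and}\qquad\frac{\nabla H(p)}\delta\to0.
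\end{equation}

\noindent{\bf Step 5. Conclusion.}
Suppose that $F=o(\delta)$ along a subsequence. Then $\Xi=0$ for every choice of the points $p$, and~\eqref{Hlimit} gives $\|H\|_{C^1(\Sigma)}=o(\delta)$.

Also, $\psi_\infty=cg_1'$. By~\eqref{vertical} and~\eqref{graph}, both $\Psi$ and $(V-N(U))/\delta$ converge to $c\,m_1'$. Hence $v-V=o(\delta)$ at bounded distance from $\Sigma$. By~\eqref{away3}, the same holds in the whole space. Thus $\delta=o(\delta)$, which is absurd. This proves~\eqref{main}.

The bounds in~\eqref{tails} now follow from~\eqref{away1}, \eqref{away2} and~\eqref{interp}.

Finally, $\Gamma>0$ outside $B_T$, by~\eqref{G2}. After a dilation by $1/D$, the function $2-M(d_1)$ approaches four times the indicator of a halfspace at distance $\ell/D$. Thus, by~\eqref{Z} and dominated convergence,
$$\int\Gamma Z\,dy\ge-\int_{B_R}\Gamma\,\big(2-M(d_1)\big)\,dy=-D^{-2s}\big(4\gamma(D/\ell)^2+o(1)\big).$$
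Together with~\eqref{Hlimit}, this gives~\eqref{force}.
\end{proof}

\section{Separation of the sheets}\label{S:sep}

In this section we show that stability keeps the sheets apart.

\begin{proposition}\label{prop:sep}
For large $j$, we have that $D=D_\star$. In particular,
\begin{equation}\label{small}
F\le\kappa^{1.1}\qquad\text{and}\qquad\omega(T)\le C\kappa^{0.7}.
\end{equation}
\end{proposition}

The proof relies on the following version of the Liouville theorem in~\cite{Fa}.

\begin{lemma}\label{lem:Toda}
Let $c>0$ and $n\le7$. Let either $\Phi(t)=ce^{-\sqrt2t}$ and $I=[0,+\infty)$, or $\Phi(t)=ct^{-2}$ and $I=[1,+\infty)$. Then, there is no function $z:\R^{n-1}\to I$ of class $C^1\cap W^{2,2}_{\rm loc}$ such that
$$\Delta z\le\Phi(z)\qquad\text{and}\qquad\int|\Phi'(z)|\zeta^2\le\int|\nabla\zeta|^2\quad\text{for all }\zeta\in C^\infty_c(\R^{n-1}).$$
\end{lemma}

\begin{proof}
Let $a:=15/8$ and $W:=\Phi(z)^a$. Since $\Phi$ is decreasing and log-convex,
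$$W\Delta W\ge|\nabla W|^2-a|\Phi'(z)|W^2.$$
We multiply by $\eta^2$, integrate by parts and use the second assumption with $\zeta:=W\eta$. This gives
$$2\int|\nabla W|^2\eta^2\le a\int|\nabla(W\eta)|^2+2\int W|\eta||\nabla W||\nabla\eta|.$$
As $a<2$, we obtain
$$\int|\Phi'(z)|W^2\eta^2\le\int|\nabla(W\eta)|^2\le C\int W^2|\nabla\eta|^2.$$
In both cases $\Phi^{3/2}\le C|\Phi'|$ on $I$. We take $\eta:=\eta_0^4$, with $\eta_0$ a standard cutoff at scale $L$. By H\"older's inequality,
$$\int\Phi(z)^{21/4}\eta_0^8\le C\int|\nabla\eta_0|^7\le CL^{n-8}.$$
Letting $L\to+\infty$, we contradict the positivity of $\Phi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sep}]
Suppose first that $D=D_\star$. Then $F\le\kappa^{1.1}$, by~\eqref{Dstar} and~\eqref{scales}. Also, either $F=\kappa^{1.4}$ or $D\ge\kappa^{-0.3}$, and in both cases $e^{-\sqrt2D}\le\kappa^{1.4}$. This gives~\eqref{small}.

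Suppose now, by contradiction, that $D=D_\Sigma<D_\star$. Then there are two adjacent sheets at distance at most $D+1$. Up to replacing $u$ with $-u$, we can take them to be $\Sigma_0$ and $\Sigma_1$ in the chart at a point $p$ with $\operatorname{dist}(p,\Sigma_1)\le D+1$.

Let $\ell:=f_1-f_0\ge D$. The distance from the point of either sheet above $x'$ to the other sheet is $(1+O(\kappa^{0.1}))\,\ell(x')$.\medskip

\noindent{\bf Step 1. The two regimes and the limit equation.}
Along a subsequence, one of the following cases occurs.
\begin{itemize}
\item[(E)] $\theta D^{-2s}=o(e^{-\sqrt2D})$. Then $D\le C|\log\kappa|$ by~\eqref{scales}, and we set
$$r^{-2}:=e^{-\sqrt2D},\qquad z:=\ell(r\,\cdot)-D,\qquad\Phi(t):=32\sigma^{-1}e^{-\sqrt2t}.$$
\item[(P)] $e^{-\sqrt2D}\le C\theta D^{-2s}$. Then we set
$$r^{-2}:=\theta D^{-1-2s},\qquad z:=\ell(r\,\cdot)/D,\qquad\Phi(t):=32\gamma\sigma^{-1}t^{-2}.$$
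\end{itemize}
In both cases, by~\eqref{scales},
\begin{equation}\label{r}
F/D\le Cr^{-2},\qquad D=o(r),\qquad r=o(R),\qquad De^{-\sqrt2D}=o(1/r).
\end{equation}

The normal $\nu$ points upwards on $\Sigma_0$ and downwards on $\Sigma_1$. Subtracting the two mean curvature equations, we find
$$\operatorname{div}(\mathbf a\nabla\ell)=-H(x',f_0)-H(x',f_1),$$
where the matrix $\mathbf a$ tends uniformly to the identity. By~\eqref{main}, the corresponding equation for $z$ has bounded right-hand side. Moreover, $z\ge0$ and $z(0)\le2$.

By the Harnack inequality and the De Giorgi--Nash estimates, $z$ converges, locally uniformly and weakly in $H^1_{\rm loc}$, to a function $z_\infty$ with bounded Laplacian. In particular, $\ell=O(D)$ in every ball of radius $O(r)$.

From~\eqref{force} we deduce that
\begin{equation}\label{Toda1}
\Delta z_\infty\le\Phi(z_\infty).
\end{equation}
This is immediate in case (E). In case (P), the exponential term disappears in the open set $\{z_\infty>1\}$, while $\Delta z_\infty=0$ almost everywhere in $\{z_\infty=1\}$.\medskip

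\noindent{\bf Step 2. The test function.}
Let $\zeta\in C^\infty_c(\R^{n-1})$, $\zeta_r:=\zeta(\cdot/r)$ and $S_i:=B_R\cap\{|d_i|<2D/5\}$. We use~\eqref{BS2} with
$$\eta(x):=\zeta_r(x')\big(\chi_{S_0}(x)-\chi_{S_1}(x)\big).$$
On $S_i$, we write $a:=x_n-f_i(x')$. By Lemma~\ref{lem:compact} and~\eqref{tails},
\begin{equation}\label{mu}
\partial_nv\to(-1)^im_1'(a)\qquad\text{and}\qquad|\partial_nv|\le Ce^{-2|a|}+C\theta(1+|a|)^{-3}.
\end{equation}
The convergence is locally uniform in $a$, and uniform in $i$ and $x'$.

The pairs $(x,y)$ which lie in the same tube contribute to~\eqref{BS2} the quantity
\begin{equation}\label{self}
\sum_{i=0}^1\frac12\iint_{S_i\times S_i}G(x-y)\,\partial_nv(x)\,\partial_nv(y)\big(\zeta_r(x')-\zeta_r(y')\big)^2=r^{n-3}\Big(2\sigma\int|\nabla\zeta|^2+o(1)\Big).
\end{equation}
Here we used~\eqref{tension} and dominated convergence. The latter is justified by~\eqref{mu}, by the inequality $G(y)\le G(y',0)$, and by the integrable bound for $|y'|^2G(y',0)$ given in~\eqref{G1}.

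For the other pairs, we fix $i\in\{0,1\}$ and $x'$ in the support of $\zeta_r$, and we integrate in $x_n$ and $y$, with $x\in S_i$. Errors of order $o(r^{-2})$ are then negligible.

The points $y\notin B_R$ contribute $O(R^{-2s})$. By~\eqref{tails}, \eqref{shield1} and~\eqref{mult}, the points of $B_R$ outside all the tubes contribute at most
$$C\omega(2D/5)^{1.9}\int_0^{2D/5}\omega(t)^{1.9}\,\omega(2D/5-t)\,dt\le C\omega(2D/5)^{2.9}.$$
Both quantities are $o(F/D)$. It remains to consider $y\in S_k$, with $k\ne i$. For this, we split $G=Y+\theta\Gamma$.\medskip

\noindent{\bf Step 3. The exponential interaction.}
If $|k-i|\ge2$, the two tubes are at distance at least $6D/5$, and the contribution of $Y$ is $o(F/D)$. The same holds for the points with $|x'-y'|\ge\varrho$.

Let $|k-i|=1$ and $\lambda:=|f_k(x')-f_i(x')|$. Denote by $a$ and $b$ the vertical distances of $x$ and $y$ from their sheets, each counted positively towards the other sheet. For $|x'-y'|\le\varrho$ we have $|x_n-y_n|=\lambda-a-b+o(1)$. Hence, by~\eqref{Y}, the integral of $Y(x-y)$ over these $y'$ equals
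$$\frac{1+o(1)}{2\sqrt2}\,e^{-\sqrt2(\lambda-a-b)}+O(e^{-\varrho}).$$
Since $\lambda-a-b\ge D/6$, the second term of the bound in~\eqref{mu} accounts for at most $C\theta e^{-D/6}=o(F/D)$. The first term allows dominated convergence. Recalling~\eqref{moments}, we get
$$\iint Y(x-y)\,\partial_nv(x)\,\partial_nv(y)\,dy\,dx_n=-\big(16\sqrt2+o(1)\big)e^{-\sqrt2\lambda}+o(F/D).$$

If $k\notin\{0,1\}$, the weight $\eta(x)(\eta(x)-\eta(y))$ equals $\zeta_r^2(x')$. The corresponding term is nonpositive up to a negligible error, and we discard it.

If $k\in\{0,1\}$, the weight is $2\zeta_r^2(x')+O(D/r)$, and the resulting error is $o(r^{-2})$ by~\eqref{r}. Summing over $i$, the contribution of $Y$ is at most
\begin{equation}\label{crossE}
-\big(64\sqrt2+o(1)\big)e^{-\sqrt2\ell(x')}\zeta_r^2(x')+o(r^{-2}).
\end{equation}

\noindent{\bf Step 4. The algebraic interaction.}
Let $t_k:=(f_k(x')-f_0(x'))/D$. We dilate by $1/D$ around $(x',f_0(x'))$. The sheets then approach the planes $\{y_n=t_k\}$. By~\eqref{mu} and~\eqref{moments}, $\partial_nv\,\chi_{S_k}$ concentrates on the $k$-th plane, with density $4(-1)^k$. Moreover,
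$$c_n\int_{\R^{n-1}}\frac{dy'}{(|y'|^2+t^2)^{(n+2)/2}}=\frac{2\gamma}{|t|^3}.$$
The tubes $S_i$ and $S_k$ are at distance at least $|k-i|D/5$, so their interaction through $\Gamma$ is bounded by $C(|k-i|D)^{-1-2s}$. We can thus use~\eqref{G2} and pass to the limit term by term. The contribution of $\theta\Gamma$, summed over $i$, is
$$32\gamma\,\theta D^{-1-2s}\,\zeta_r^2(x')\bigg[-\frac4{t_1^3}+\sum_{k\ne0,1}(-1)^k\Big(\frac1{|t_k|^3}-\frac1{|t_k-t_1|^3}\Big)\bigg]+o(r^{-2}).$$
The sums over $k\ge2$ and over $k\le-1$ are alternating and start with a negative term. The absolute values of their terms decrease, by the convexity of $t^{-3}$. So both sums are nonpositive, and the contribution of $\theta\Gamma$ is at most
\begin{equation}\label{crossP}
-128\gamma\,\theta D^{-1-2s}\big(D/\ell(x')\big)^3\zeta_r^2(x')+o(r^{-2}).
\end{equation}

We now integrate~\eqref{crossE} and~\eqref{crossP} in $x'$, add~\eqref{self} and divide by $2\sigma r^{n-3}$. We discard the main term of~\eqref{crossP} in case (E), and that of~\eqref{crossE} in case (P). In the limit, \eqref{BS2} becomes
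$$\int|\Phi'(z_\infty)|\zeta^2\le\int|\nabla\zeta|^2.$$
This and~\eqref{Toda1} contradict Lemma~\ref{lem:Toda}.
\end{proof}

\section{The limit hypersurface and proof of Theorem~\ref{th:stable}}\label{S:stable}

We can now look at the nodal set at the scale of its curvature.

\begin{proposition}\label{prop:limit}
Under the assumption made at the beginning of Section~\ref{S:nodal}, statement $(B_n)$ fails.
\end{proposition}

\begin{proof}
\noindent{\bf Step 1. Convergence.}
We place the origin at a point of $\Sigma$ where $|A|\ge\kappa/2$. By~\eqref{main} and~\eqref{small}, $\|H\|_{C^1(\Sigma)}\le C\kappa^{1.1}$. Hence the mean curvature of $\kappa\Sigma$ tends to zero uniformly and is bounded in $C^{0,1/10}$. The second fundamental form of $\kappa\Sigma$ is bounded by $1$.

By the Schauder estimates, $\kappa\Sigma$ is locally a graph with uniform $C^{2,1/10}$ bounds. Therefore its component through the origin converges, in the pointed $C^2$ sense, to a complete, connected, two-sided minimal immersion $\Sigma_\infty$. This satisfies $|A_\infty|\le1$ and $|A_\infty(0)|\ge\frac12$. It remains to prove that $\Sigma_\infty$ is stable.

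Let $S:=\{|d|<T\}$, and let $\pi:S\to\Sigma$ be the nearest point projection. We extend functions from $\Sigma$ to $S$ by composing with $\pi$, and we set
$$\mu:=(\nu\cdot\nabla v)^+\chi_S\qquad\text{and}\qquad\nabla^\top v:=\nabla v-(\nu\cdot\nabla v)\nu.$$

\noindent{\bf Step 2. Tangential derivatives.}
We claim that
\begin{equation}\label{tang}
|\nabla^\top v|\le C\kappa^{1.05}\qquad\text{in }S.
\end{equation}
Let $y\in S$ and work in the chart at $\pi(y)$. Consider a segment of length $\kappa^{0.05}$ which starts at $y$ and is orthogonal to $\nu(y)$. On it, $d_0$ oscillates by at most $C\kappa^{1.1}$. Also, $|v-m(d_0)|\le CF$ there, by~\eqref{main} and~\eqref{tails}. So $v$ oscillates by at most $C\kappa^{1.1}$, and~\eqref{tang} follows from~\eqref{interp} with $k=22$.\medskip

\noindent{\bf Step 3. The other sheets have a favorable sign.}
Let $x=p+t\nu(p)\in S$ and work in the chart at $p$. The part of the tube around $\Sigma_0$ lying over $\{|y'|<R\}$ is
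$$S_p:=\{|y'|<R,\ b_-(y')<y_n<b_+(y')\},\qquad\text{with }|b_\pm(y')\mp T|\le C\kappa|y'|^2.$$
We estimate from above the quantity
$$\nu\cdot\nabla u(x)=\int G(y',y_n-t)\,\partial_nv(y)\,dy.$$
After an integration by parts in $y_n$, the region $\{|y'|\ge R\}$ contributes $O(R^{-1-2s})=o(\kappa^2)$.

For $|y'|<R$, we integrate by parts above the tube. Since $0\le2-v\le4$ and $G(y',y_n-t)$ decreases for $y_n>t$, we get
\begin{equation}\label{above}
\begin{split}
\int_{b_+}^{+\infty}G(y',y_n-t)\,\partial_nv\,dy_n&\le G(y',b_+-t)\big(2-v(y',b_+)\big)\\
&\qquad+4\big(G(y',0)-G(y',b_+-t)\big)\chi_{\{b_+<t\}}.
\end{split}
\end{equation}
We have that
$$\int_{\{|y'|<R\}}G(y',b_+-t)\,dy'\le C\omega(T-t).$$
For $T-t\le2$, this follows from~\eqref{G1}. Otherwise, we use $b_+=T+o(1)$ in $\{|y'|\le\varrho\}$ to estimate $Y$, and $|(y',b_+-t)|\ge\max\{|y'|,T-t\}$ to estimate $\Gamma$. Thus, by~\eqref{tails}, the first term in~\eqref{above} has integral at most $C\omega(T)^2\omega(T-t)$.

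Where $b_+<t$, we have both $t-b_+\le C\kappa|y'|^2$ and $T-t\le C\kappa|y'|^2$. By~\eqref{G1}, the second term in~\eqref{above} is at most
$$C\kappa^2|y'|^{2-n}(1+|y'|)^{-2s}\,\chi_{\{C\kappa|y'|^2\ge T-t\}}.$$
Its integral is $O(\kappa^2)$, and it is $o(\kappa^2)$ if $t\le T-1$. The region below the tube is treated in the same way, with $2+v$ in place of $2-v$.

For $y\in S_p$, we have $|\nu(x)-\nu(y)|\le C\kappa|y'|=o(1)$. Hence, by~\eqref{tang},
$$\nu(x)\cdot\nabla v(y)\le\Big(1-\frac12|\nu(x)-\nu(y)|^2\Big)\mu(y)+C\kappa^{2.05}|y'|.$$
The last term contributes $o(\kappa^2)$, since $\int|y|G\,dy\le C$.

For $x,y\in S$, let us write $x\sim y$ if $\operatorname{dist}_\Sigma(\pi(x),\pi(y))<R/2$. These points $y$ belong to $S_p$, and by~\eqref{tails} the rest of $S_p$ contributes $O(R^{-1-2s})$. Altogether,
\begin{equation}\label{sub}
\nu\cdot\nabla u(x)\le\int_{\{y\sim x\}}G(x-y)\Big(1-\frac12|\nu(x)-\nu(y)|^2\Big)\mu(y)\,dy+e(t),
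\end{equation}
where
$$e(t):=C\omega(T)^2\omega(T-|t|)+C\kappa^2\chi_{\{|t|>T-1\}}+o(\kappa^2).$$
By~\eqref{tails}, \eqref{mult} and~\eqref{small},
\begin{equation}\label{err}
\int_{-T}^T\mu(p+t\nu(p))\,e(t)\,dt\le C\omega(T)^3+o(\kappa^2)=o(\kappa^2).
\end{equation}

\noindent{\bf Step 4. Stability.}
Let $\zeta_\infty\in C^1_c(\Sigma_\infty)$ be nonnegative. By the convergence in Step~1, it corresponds to a function $\zeta$ on $\Sigma$, with $|\nabla\zeta|\le C\kappa$, whose support has area at most $C\kappa^{1-n}$.

We take $\xi:=\zeta\,(\nu\cdot\nabla u)^+\chi_S$ in~\eqref{BS}, and we obtain
$$\iint_{\{x\sim y\}}G(x-y)\,(\zeta\mu)(x)\,(\zeta\mu)(y)\le\int\zeta^2\mu\;\nu\cdot\nabla u.$$
The Jacobian of the normal coordinates in $S$ is $1+O(\kappa T)=1+o(1)$. Inserting~\eqref{sub} and~\eqref{err} and symmetrizing, we find that
$$\frac12\iint_{\{x\sim y\}}G(x-y)\mu(x)\mu(y)\Big[\big(\zeta(x)-\zeta(y)\big)^2-\zeta^2(x)|\nu(x)-\nu(y)|^2\Big]\ge-o(\kappa^{3-n}).$$
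In the chart at $\pi(x)$, the function $\mu$ converges to $m_1'$. The bracket, divided by $\kappa^2$, is bounded by $C|y'|^2$ and converges to
$$(\nabla\zeta_\infty\cdot y')^2-\zeta_\infty^2|A_\infty y'|^2.$$
We multiply by $\kappa^{n-3}$ and pass to the limit as in~\eqref{self}. By~\eqref{tension},
$$\sigma\int_{\Sigma_\infty}\big(|\nabla\zeta_\infty|^2-|A_\infty|^2\zeta_\infty^2\big)\ge0.$$
Hence $\Sigma_\infty$ is stable. Since it is not flat, $(B_n)$ fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stable}]
By adding variables, it suffices to consider $n=6$. If the claim were false, there would be a sequence as in Section~\ref{S:nodal}. Then Proposition~\ref{prop:limit} would contradict $(B_6)$.
\end{proof}

\section{Monotone solutions and proof of Theorems~\ref{th:monotone} and~\ref{th:last}}\label{S:monotone}

The passage from stable to monotone solutions follows known lines, see e.g.~\cite{DFV,FS}. We say that a solution $u$ is a \emph{minimizer} if, in every ball, it minimizes the energy associated with~\eqref{AC} among the functions which agree with $u$ outside the ball.

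For $s\in(\frac12,1)$, Savin~\cite{Sa18} proved that a solution $u$ is one-dimensional in each of the following cases:
\begin{itemize}
\item[(S1)] $u$ is a minimizer and $n\le7$;
\item[(S2)] $\partial_nu>0$, $u\to\pm1$ as $x_n\to\pm\infty$, and $n\le8$;
\item[(S3)] $u$ is a minimizer and, along a sequence $L\to+\infty$, the set $\{u=0\}\cap B_L$ lies within distance $o(L)$ of a hyperplane through the origin.
\end{itemize}

\begin{lemma}\label{lem:min}
Let $u$ be a solution with $\partial_nu>0$. Suppose that each of the limits $u^\pm:=\lim_{x_n\to\pm\infty}u$ is either a planar layer or one of the constants $\pm1$. Then $u$ is a minimizer.
\end{lemma}

\begin{proof}
Let $w$ minimize the energy in a ball $B$, with $w=u$ outside $B$. Then $w$ is continuous in $\R^n$, solves the equation in $B$, and satisfies $|w|<1$. A solution which is strictly above, or strictly below, $w$ outside $B$ cannot touch $w$ from that side in $B$. This is seen by evaluating the two equations at the contact point.

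We claim that $w<u^+$. This is clear if $u^+\equiv1$. Otherwise, $u^+$ is a planar layer, and its translates increase to $1$ locally uniformly. Sliding them back to $u^+$ gives the claim. Similarly, $w>u^-$.

Hence $u(\cdot-\tau e_n)<w<u(\cdot+\tau e_n)$ for large $\tau$. Decreasing $\tau$ to zero, we get $w=u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:monotone}]
The function $\partial_nu$ is a positive solution of the linearized equation, so $u$ is stable. If $n\le6$, we conclude by Theorem~\ref{th:stable}.

If $n=7$, the limits $u^\pm$ are stable solutions in $\R^6$. By Theorem~\ref{th:stable} and Lemma~\ref{lem:min}, $u$ is a minimizer. By (S1), it is one-dimensional. Being stable and nonconstant, it is a planar layer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:last}]
The statement on stable solutions in $\R^7$ follows from Proposition~\ref{prop:limit} and $(B_7)$.

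Let now $u$ be a solution in $\R^8$ with $\partial_8u>0$. As above, $u$ is a minimizer, and it suffices to show that it is one-dimensional. If $u^\pm\equiv\pm1$, we use (S2).

Otherwise, one of the limits is a planar layer. Then $u$ changes sign, and one of the sets $\{u>0\}$ and $\{u<0\}$ contains a halfspace. We use the $\Gamma$-convergence theorem and the density estimates in~\cite{SV12,SV14}. Along a sequence $L\to+\infty$, the sets $L^{-1}\{u>0\}$ converge to a local minimizer $E$ of the classical perimeter, with $0\in\partial E$, and the sets $L^{-1}\{u=0\}$ converge locally uniformly to $\partial E$.

Either $E$ or its complement contains a halfspace, so $E$ is a halfspace by~\cite[Theorem~17.4]{Gi}. The conclusion follows from (S3).
\end{proof}

\end{document}
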